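\documentclass[reqno,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title{A Killip--Simon Theorem for Sets With Infinitely Many Gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

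\begin{abstract}
The Killip--Simon theorem was extended to periodic spectra by Damanik, Killip, and Simon and to finite gap sets by Yuditskii. We extend it to all Parreau--Widom sets, by means of a sum rule with nonnegative terms that holds for every perfect compact set of positive measure. The Jacobi parameters are compared with a point of the isospectral torus selected by interpolation at one energy in each gap. The classical condition of $\ell^2$ approach to the torus remains necessary, but we show that it is no longer sufficient.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the relation between a measure and the recursion coefficients of its orthogonal polynomials when the essential support may be a Cantor set.

Let $d\mu=f\,dx+d\mu_{\mathrm s}$ be a probability measure on $\R$ with compact, infinite support. Its monic orthogonal polynomials obey
\[
xP_n=P_{n+1}+b_{n+1}P_n+a_n^2P_{n-1}
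\]
and $J$ denotes the half-line Jacobi matrix with parameters $\{a_n,b_n\}_{n=1}^\infty$. All Jacobi matrices below are bounded and have $a_n>0$.

Throughout, $E\subset\R$ is compact, has no isolated points, and has positive Lebesgue measure. The eigenvalues of $J$ outside $E$ are called $\lambda_k$. For a two-sided Jacobi matrix $K$, let $m_\pm$ be the $m$-functions of its restrictions to $\pm[1,\infty)$, and put
\[
M_-(z)=z-b_0+a_{-1}^2m_-(z)\qquad M_+(z)=a_0^2m_+(z)
\]
The isospectral torus $\T_E$ consists of those $K$ with $\sigma(K)\subset E$ that are reflectionless, that is, $M_-(x+i0)=-\overline{M_+(x+i0)}$ for a.e.\ $x\in E$. It is shift invariant, and we give it the product topology. As in \cite{DKS}, set
\[
d_m(J,\T_E)=\inf_{K\in\T_E}\sum_{k=0}^\infty e^{-k}\bigl(|a_{m+k}-a_k(K)|+|b_{m+k}-b_k(K)|\bigr)
\]

The results we build on concern the conditions $\sigma_\ess(J)=E$ and
\begin{equation}\label{old}
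\sum_k\dist(\lambda_k,E)^{3/2}<\infty\qquad \int_E\dist(x,\R\setminus E)^{1/2}\log f\,dx>-\infty
\end{equation}

\smallskip\noindent(1) \emph{One interval} \cite{KS}. For $E=[-2,2]$ they hold if and only if $\sum(a_n-1)^2+b_n^2<\infty$.

\smallskip\noindent(2) \emph{Periodic spectra} \cite[Theorem~1.4]{DKS}. If $E$ is the spectrum of a periodic matrix with all gaps open, they hold if and only if
\begin{equation}\label{dks}
\sum_m d_m(J,\T_E)^2<\infty
\end{equation}

\noindent(3) \emph{Finite gap sets} \cite{Y}. For any finite union of intervals, they hold if and only if the parameters are, up to $\ell^2$ errors, those read off along an orbit in $\T_E$ that is itself perturbed by $\ell^2$ increments.

\smallskip
Related sum rules are known for polynomial external fields \cite{GNR} and for operator-valued coefficients with free or periodic background \cite{Mis}. With infinitely many gaps, there are theorems of Szeg\H{o} type \cite{PY,Chr} and of Denisov--Rakhmanov type \cite{Rem}, but we know of no Killip--Simon theorem. Even the statement needs thought: the weight in \eqref{old} vanishes identically on a Cantor set.

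Let $[e_-,e_+]$ be the convex hull of $E$, and let $U_j=(l_j,r_j)$, $j\ge1$, be the bounded gaps. Fix points $c_j\in U_j$ with $\dist(c_j,E)\ge\delta|U_j|$ for some $\delta\in(0,\frac12)$; the midpoints will do. Define
\begin{equation}\label{h}
h(z)=\sqrt{(z-e_-)(z-e_+)}\,\prod_j\frac{\sqrt{(z-l_j)(z-r_j)}}{z-c_j}
\end{equation}
with $h(z)\sim z$ at infinity. This is a Herglotz function, and $h(x+i0)=iw(x)$ with $w>0$ a.e.\ on $E$. Put $F=0$ on $E$ and $F(c_j)=\infty$. On each component of $\R\setminus(E\cup\{c_j\}_j)$, let $F>0$ be the primitive of $h$ that vanishes at the endpoint lying in $E$. The spectral side of our sum rule is
\begin{equation}\label{S}
\cS(\mu)=\frac1{2\pi}\int_E w\log\Bigl(\frac{f_*}{f}\Bigr)dx+\Tr F(J)\qquad f_*=\frac{w}{\int_Ew\,dx}
\end{equation}
Both terms lie in $[0,\infty]$, the first being a multiple of a relative entropy.

For the coefficient side we need new coordinates on $\T_E$. Let $\Theta=\prod_j(\R\cup\{\infty\})$, with one circle for each gap.

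\begin{theorem}\label{T1}
Each of the maps $K\mapsto(M_-(c_j))_j$ and $K\mapsto(a_{-1}^2m_-(c_j))_j$ is a homeomorphism of $\T_E$ onto $\Theta$.
\end{theorem}

For $\theta\in\Theta$, let $\hat a(\theta)$ and $\hat b(\theta)$ be the entries $a_0$ and $b_0$ of its preimage under the first map. Let $\check a(\theta)$ be the entry $a_{-1}$ of its preimage under the second. Given $J$, put
\[
\theta_n=\Bigl(\frac{P_n(c_j)}{P_{n-1}(c_j)}\Bigr)_j\qquad \hat a_n=\hat a(\theta_n)\qquad\hat b_n=\hat b(\theta_n)
\]
So $\hat a_n,\hat b_n$ come from the one element of $\T_E$ whose solutions decaying at $-\infty$ match the orthogonal polynomials at site $n$, at all the energies $c_j$. They depend only on $b_1,a_1,\dots,a_{n-1},b_n$.

Let $g(z,x)$ be the Green's function of $\Omega=(\C\cup\{\infty\})\setminus E$, and $g(z)=g(z,\infty)$. Recall that $E$ is a \emph{Parreau--Widom set} if it is regular for the Dirichlet problem and
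\[
W=\sum_j\max_{U_j}g<\infty
\]
This class contains all homogeneous sets \cite{JM}, that is, those for which $|E\cap(x-r,x+r)|/r$ is bounded away from zero for $x\in E$ and $0<r\le1$. Our main result is

\begin{theorem}\label{T2}
Let $E$ be a Parreau--Widom set. Then
\begin{equation}\label{l2}
\sum_{n=1}^\infty(a_n-\hat a_n)^2+(b_n-\hat b_n)^2<\infty
\end{equation}
if and only if
\begin{enumerate}
\item[(i)] $\sigma_\ess(J)\subset E$,
\item[(ii)] $\sum_kF(\lambda_k)<\infty$, and
\item[(iii)] $\int_Ew\log f\,dx>-\infty$.
\end{enumerate}
More precisely, with $G(a)=a^2-1-\log a^2$,
\begin{equation}\label{two}
e^{-4W}\cS(\mu)\le\sum_{n=1}^\infty\Bigl[\tfrac12(b_n-\hat b_n)^2+\Capa(E)^2\,G(a_n/\hat a_n)\Bigr]\le e^{4W}\cS(\mu)
\end{equation}
\end{theorem}

\begin{remarks}
1. For $E=[-2,2]$ we have $W=0$, $\hat a=1$, and $\hat b=0$, so \eqref{two} is the $P_2$ sum rule of \cite{KS}.

2. For a finite gap set, (ii) and (iii) are exactly \eqref{old}, provided the $c_j$ are chosen not to be eigenvalues of $J$.
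\end{remarks}

The logarithmic poles of $F$ can be averaged out. Let $\nu$ be the measure under which the $c_j$ are independent and uniform on the middle thirds of the gaps. Let $\bar w$ and $\bar F$ be the $\nu$-means of $w$ and $F$; they depend only on $E$.

\begin{corollary}\label{C3}
Let $E$ be a Parreau--Widom set. The sum in \eqref{l2} has finite $\nu$-mean if and only if {\rm(i)--(iii)} hold with $\bar w,\bar F$ in place of $w,F$. Moreover, $\bar w$ is bounded and $\bar F(x)\le C|U_j|^{-1/2}\dist(x,E)^{3/2}$ on $U_j$, with $C$ independent of $j$.
\end{corollary}

Behind these results is an identity that needs no potential-theoretic hypothesis. With operations on $\theta_n$ taken coordinatewise, define
\[
D_n^b(t)=t-\hat b(\theta_n+b_n-t)\quad(t\in\R)\qquad D_n^a(t)=1-t^{-1}\,\check a(-t/\theta_n)^2\quad(t>0)
\]

\begin{theorem}\label{T4}
Let $E$ be any compact set of positive measure without isolated points. The functions $D_n^b$ and $D_n^a$ are continuous and nondecreasing, $D_n^b$ has a zero $t_n$, and $D_n^a(\hat a_n^2)=0$. For every $J$,
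\begin{equation}\label{sumrule}
\cS(\mu)=\sum_{n=1}^\infty\biggl[\int_{t_n}^{b_n}D_n^b(t)\,dt+\int_{\hat a_n^2}^{a_n^2}D_n^a(t)\,dt\biggr]
\end{equation}
All terms are nonnegative, and both sides may be infinite.
\end{theorem}

It is natural to hope that \eqref{l2} can be replaced by \eqref{dks}. One implication survives and the other fails.

\begin{theorem}\label{T5}
If $E$ is a Parreau--Widom set and {\rm(i)--(iii)} hold, either for $w,F$ or for $\bar w,\bar F$, then \eqref{dks} holds.
\end{theorem}

\begin{theorem}\label{T6}
There are a homogeneous set $E$ and a real sequence $v\in\bigcap_{q>1}\ell^q$ such that, for every $K\in\T_E$, the half-line matrix with $a_n=a_n(K)$ and $b_n=b_n(K)+v_n$ has no absolutely continuous spectrum. In particular, \eqref{dks} holds while $f=0$ a.e.
\end{theorem}

\begin{remarks}
1. No choice of weights in \eqref{old} can therefore make \eqref{dks} imply a quasi-Szeg\H{o} condition on this set.

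2. The unperturbed matrix has $f>0$ a.e.\ on $E$. So the $\ell^2$ stability of absolutely continuous spectrum conjectured by Kiselev, Last, and Simon \cite[remark after Theorem~1.6]{KLS} fails for Jacobi backgrounds. We claim nothing about backgrounds with $a_n\equiv1$.
\end{remarks}

The role of the magic formula of \cite{DKS} is played here by a four-point identity (Theorem~\ref{T31}). It shows that if finitely many Jacobi parameters are prescribed, then $\cS$ is minimized by continuing them with half of an element of $\T_E$, and that the minimum is convex in the last $b_n$ or $a_n^2$.

Several ingredients are borrowed. Placing one pole in each gap is Yuditskii's idea \cite{Y}; he uses the zeros of the Ahlfors function. Step-by-step sum rules and semicontinuity come from \cite{KS}, and the use of the transmission coefficient from \cite{DK}. Predicting a coefficient from earlier ones recalls Remling's Oracle Theorem \cite{Rem}. Dirichlet data identify $\T_E$ with a torus under additional hypotheses on $E$ \cite{SY,PR}. The example combines barriers, as in \cite{SS}, with a slowly varying shift of the energy, as in \cite{Last}.

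Our results have limits. We do not know whether the equivalence in Theorem~\ref{T2} needs the Parreau--Widom hypothesis; without it we have only \eqref{sumrule}. Also, $\hat a$ and $\hat b$ are defined by an interpolation problem rather than a closed formula, and we do not treat the unit circle.

The paper is organized as follows. Section~\ref{s2} recalls known facts. Section~\ref{s3} proves the four-point identity, from which Sections~\ref{s4} and~\ref{s5} derive Theorems~\ref{T1} and~\ref{T4}. Section~\ref{s6} proves Theorem~\ref{T2} and its corollary. Sections~\ref{s7} and~\ref{s8} prove Theorems~\ref{T5} and~\ref{T6}.

\section{Review of Reflectionless Matrices}\label{s2}

The background for this section can be found in \cite{CSZ,Rem,Sim}.

\subsection{Weyl Functions}\label{ssW}
Let $\cH$ be the set of functions that are meromorphic on $\Omega$, real on $\R\setminus E$, and map the upper half-plane $\C_+$ into itself. Their zeros and poles are simple. Each is determined by its boundary values on $E$, and these are nonzero a.e.

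If $\sigma(K)\subset E$, then $M_\pm\in\cH$, and these two functions determine $K$. Let $u^\pm$ be the solutions of $Ku=zu$ that are $\ell^2$ at $\pm\infty$, normalized by $a_0(u_0^-u_1^+-u_1^-u_0^+)=1$. The resolvent has entries $\cG_{mn}=u_m^-u_n^+$ for $m\le n$, and
\[
M_\pm=\mp a_0u_1^\pm/u_0^\pm\qquad \cG_{00}=-(M_-+M_+)^{-1}
\]
Since $K$ has no eigenvalue off $E$, the values $M_-(x)$ and $-M_+(x)$ are distinct in $\R\cup\{\infty\}$ for $x\in\R\setminus E$.

If uniformly bounded matrices converge entrywise and their spectra avoid a fixed neighborhood of $c_j$, then the values $M_-(c_j)$ converge in $\R\cup\{\infty\}$. Indeed, the $\cG_{mn}(c_j)$ converge, and $(\cG_{0n},\cG_{1n})$ is a nonzero multiple of $(u_0^-,u_1^-)$ for $n=1$ or $n=2$.

\subsection{Compactness}\label{ssC}
If $K$ is reflectionless on $E$, then $\Ima\cG_{00}=|\cG_{00}|$ and $\Ima M_+=(2|\cG_{00}|)^{-1}$ a.e.\ on $E$. The Schwarz inequality gives
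\[
|E|^2\le\int_E|\cG_{00}|\,dx\int_E|\cG_{00}|^{-1}dx\le2\pi^2a_0^2
\]
So all $a_n$ are bounded below by a constant depending only on $|E|$. The matrices that are reflectionless on $E$ and obey a fixed norm bound form a compact set \cite[Proposition~4.1]{Rem}. Hence $\T_E$ is compact.

\subsection{Finite Gap Sets}
Let $E_\ell=[e_-,e_+]\setminus\bigcup_{j\le\ell}U_j$, with Green's function $g_\ell\le g$. These sets decrease to $E$. (If $E$ has finitely many gaps, $\ell$ stops at their number.) The space $\T_{E_\ell}$ is an $\ell$-dimensional torus.

Glue two copies of the complement of $E_\ell$ along $E_\ell$ to form the usual hyperelliptic surface, and label the sheets $\up$ and $\dn$. The points over $\overline{U_j}$ form a circle $T_j$. For $K\in\T_{E_\ell}$, the functions $M_-$ and $-M_+$ are the branches $M_\up$ and $M_\dn$ of a meromorphic function $M$ of degree $\ell+1$. It has one pole at $\infty_\up$ and one on each $T_j$.

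Let $\Psi$ be meromorphic on the surface and real over $\R\setminus E_\ell$. Suppose its divisor consists of $k(\infty_\dn-\infty_\up)$ and of zeros and poles on the circles $T_j$, with projections $x_i$ listed with multiplicity. Since $|\Psi_\up|=|\Psi_\dn|$ on $E_\ell$, the maximum principle gives
\begin{equation}\label{green}
\log|\Psi_\up(z)/\Psi_\dn(z)|=2k\,g_\ell(z)+\sum_i\pm g_\ell(z,x_i)
\end{equation}
for suitable signs. Here $g_\ell(z,x)=0$ when $x$ is a band edge.

\section{The Four-Point Identity}\label{s3}

For $A,B\in\cH$, let $Z(A,B)$ be the set of $x\in\R\setminus E$ at which $A(x)=-B(x)$ in $\R\cup\{\infty\}$. Define
\[
\cI(A,B)=\frac1{2\pi}\int_Ew\log\biggl(\frac{|A+B|^2}{4\Ima A\,\Ima B}\biggr)dx+\sum_{x\in Z(A,B)}F(x)
\]
The integrand is nonnegative and vanishes only where $A=-\bar B$. We have $\cI(M_-,M_+)=0$ on $\T_E$. Directly from the definition,
\begin{equation}\label{inv}
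\cI(A,B)=\cI(sA,sB)=\cI(-1/A,-1/B)=\cI(A+q,B-q)
\end{equation}
for $s>0$ and any real polynomial $q$ that keeps both functions in $\cH$. This section is devoted to

\begin{theorem}\label{T31}
Let $A,\tilde A,B,\tilde B\in\cH$ with $A(c_j)=\tilde A(c_j)$ for all $j$. Suppose that $A$ and $\tilde A$, or else $B$ and $\tilde B$, have poles at infinity, and that $(A-\tilde A)(B-\tilde B)$ is bounded there. Then
\begin{equation}\label{four}
\cI(A,B)+\cI(\tilde A,\tilde B)=\cI(\tilde A,B)+\cI(A,\tilde B)+\rho
\end{equation}
in $[0,\infty]$, where
\[
\rho=\lim_{z\to\infty}\frac{z^2(A-\tilde A)(B-\tilde B)}{(\tilde A+B)(A+\tilde B)}
\]
\end{theorem}

Let $h_\ell$ be given by \eqref{h} with the product restricted to $j\le\ell$. Its boundary argument is $\pi/2$ on $E_\ell$, $0$ on $(l_j,c_j)$, and $\pi$ on $(c_j,r_j)$. The function $\log(h/h_\ell)$ is the Cauchy transform of a function bounded by $\frac12$ and supported on $\bigcup_{j>\ell}U_j$. It thus tends to zero both locally uniformly off $E$ and in $L^2(\R)$. This justifies what was said after \eqref{h}, and shows that $|h_\ell|\to w$ in measure on $E$.

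\begin{lemma}\label{L32}
There are $p>1$ and $C$, depending only on $\delta$ and $e_\pm$, and numbers $\sigma_{j\ell}>0$, such that
\begin{gather}
\Bigl|h_\ell(t)-\frac{\sigma_{j\ell}}{c_j-t}\Bigr|\le\frac{\sigma_{j\ell}}{\delta|U_j|}\qquad(t\in U_j,\ j\le\ell)\label{pole}\\
\int_{E_\ell}|h_\ell|^p\,dx+\sum_{j\le\ell}|U_j|\Bigl(\frac{\sigma_{j\ell}}{|U_j|}\Bigr)^p\le C\label{Lp}
\end{gather}
In particular, $\int_Ew^p\,dx\le C$.
\end{lemma}

\begin{proof}
Let $\sigma_{j\ell}/(c_j-z)$ be the principal part of $h_\ell$ at $c_j$. The remainder is increasing on $U_j$, and $h_\ell$ vanishes at both ends of $U_j$. This gives \eqref{pole}.

Write $c_j=(1-\tau_j)l_j+\tau_jr_j$. For real $x\notin\overline{U_j}$, the arithmetic-geometric mean inequality gives $|x-c_j|\ge|x-l_j|^{1-\tau_j}|x-r_j|^{\tau_j}$. So the $j$th factor of $h_\ell$ is dominated there by the $j$th factor of
\[
k_\ell(z)=\prod_{j\le\ell}\Bigl(\frac{z-l_j}{z-r_j}\Bigr)^{\tau_j-1/2}
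\]
On $\C_+$ we have $|\arg k_\ell|\le\pi(\frac12-\delta)$. For $1<p<(1-2\delta)^{-1}$, it follows that $|k_\ell|^p\le C\Rea k_\ell^p$. Since $|k_\ell(i)|\le C$, the Poisson representation gives $\int_{e_-}^{e_+}|k_\ell|^p\,dx\le C$.

Now $|h_\ell|\le C|k_\ell|$ on $E_\ell$. The same bound holds on the part of $U_j$ where $\frac14\delta|U_j|<|t-c_j|<\frac12\delta|U_j|$, because both $j$th factors are comparable to $1$ there. On that part, \eqref{pole} gives $|h_\ell|\ge\sigma_{j\ell}/(\delta|U_j|)$. This proves \eqref{Lp}.
\end{proof}

\begin{lemma}\label{L33}
Let $R$ be meromorphic on $\Omega$ and real on $\R\setminus E$. Suppose $R=e^\varphi$ on $\C_+$, where $\Ima\varphi$ is bounded, $\varphi\to0$ at each $c_j$, and $\varphi=-\rho z^{-2}+O(z^{-3})$ at infinity. Then $w\log|R|\in L^1(E)$ and, counting multiplicity,
\[
\frac1\pi\int_Ew\log|R|\,dx+\sum_{R(x)=0}F(x)=\sum_{R(x)=\infty}F(x)+\rho
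\]
The sums run over $x\in\R\setminus E$ and may both be infinite.
\end{lemma}

\begin{proof}
We have $\varphi(z)=\int\xi(t)(t-z)^{-1}dt$, where $\xi=\pi^{-1}\Ima\varphi(\cdot+i0)$ is bounded, compactly supported, and zero near each $c_j$. Hence $\varphi$ and its nontangential maximal function $\varphi^*$ lie in $L^{p'}$, where $p'$ is dual to $p$.

The product $\varphi h_\ell$ is regular at each $c_j$, lies in $H^2(\C_+)$, and equals $-\rho/z+O(z^{-2})$ at infinity. Therefore $\pi^{-1}\int\Ima(\varphi h_\ell)\,dx=\rho$, that is,
\begin{equation}\label{fin}
\frac1\pi\int_{E_\ell}|h_\ell|\log|R|\,dx+\sum_{j=0}^\ell\int_{U_j}\xi h_\ell\,dt=\rho
\end{equation}
where $U_0=\R\setminus[e_-,e_+]$.

Let $\ell\to\infty$. By \eqref{Lp} and convergence in measure, the first integral tends to $\int_Ew\log|R|$. Each term of the sum tends to $\int_{U_j}\xi h$ by dominated convergence. To control the tail, use $\varphi(c_j)=0$ to write
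\[
\int_{U_j}\frac{\xi(t)\,dt}{c_j-t}=\int_{\R\setminus U_j}\frac{\xi(t)\,dt}{t-c_j}=\Rea\varphi(c_j+i|U_j|)+O(1)
\]
The error depends only on $\delta$ and $\|\xi\|_\infty$. By \eqref{pole},
\[
\Bigl|\int_{U_j}\xi h_\ell\,dt\Bigr|\le C\sigma_{j\ell}\Bigl(1+\inf_{U_j}\varphi^*\Bigr)
\]
By \eqref{Lp} and H\"older's inequality, the sum of these terms over $N<j\le\ell$ is at most a constant times the $L^{p'}$ norm of $1+\varphi^*$ on $\bigcup_{j>N}U_j$. This tends to zero as $N\to\infty$, uniformly in $\ell$. Thus \eqref{fin} holds with $E$ and $h$ in place of $E_\ell$ and $h_\ell$, and the series converges absolutely.

On $U_j$ the function $\xi$ is integer-valued. As $t$ increases, it drops by one at a simple zero of $R$ and rises by one at a simple pole. It vanishes near $c_j$ (near infinity if $j=0$), while $F'=h$ and $F\to0$ at the gap edges. Integration by parts shows that the sum of $F$ over the zeros in $U_j$ equals the sum over the poles plus $\int_{U_j}\xi h$. Now sum over $j$.
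\end{proof}

\begin{proof}[Proof of Theorem~\ref{T31}]
If some $c_j$ lies in $Z(A,B)$, it also lies in $Z(\tilde A,B)$, and conversely. Both sides of \eqref{four} are then infinite. The same goes for $\tilde B$, so we may exclude these cases. Put
\[
R=\frac{A+B}{\tilde A+B}\cdot\frac{\tilde A+\tilde B}{A+\tilde B}=1-\frac{(A-\tilde A)(B-\tilde B)}{(\tilde A+B)(A+\tilde B)}
\]
Define $\varphi=\log R$ using the principal logarithms of the four sums, so that $|\Ima\varphi|<2\pi$.

At $c_j$, both fractions in the product tend to $1$ if $A(c_j)$ is finite. Otherwise they tend to the ratio of the residues of $A$ and $\tilde A$, which is positive, and to its reciprocal. In either case $\varphi\to0$. At infinity each sum is asymptotic to a positive multiple of $z$, so $\varphi=-\rho z^{-2}+O(z^{-3})$.

The order of $A+B$ at $x\in\R\setminus E$ is $1_{Z(A,B)}-1_{\{A=\infty\}}-1_{\{B=\infty\}}$. The last two terms cancel in $R$. So the zeros of $R$ are $Z(A,B)$ and $Z(\tilde A,\tilde B)$, and its poles are $Z(\tilde A,B)$ and $Z(A,\tilde B)$, apart from points common to both lists. On $E$, the logarithms on the left of \eqref{four} add up to those on the right plus $2\log|R|$. Lemma~\ref{L33} finishes the proof.
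\end{proof}

\section{Coordinates on the Isospectral Torus}\label{s4}

\begin{proof}[Proof of Theorem~\ref{T1}]
Both maps are continuous by Subsection~\ref{ssW}, and $\T_E$ is compact. It remains to show that they are bijective.

Suppose $K,\tilde K\in\T_E$ have the same image. Apply Theorem~\ref{T31} to the pairs $(A,B)$ and $(\tilde A,\tilde B)$ that they define. Here we take $(A,B)=(M_-,M_+)$ for the first map, and $(A,B)=(a_{-1}^2m_-,\,z-b_0+M_+)$ for the second. In both cases $\rho=0$ and the left side of \eqref{four} vanishes, so $\cI(\tilde A,B)=0$. Thus $\tilde A=-\bar B=A$ a.e.\ on $E$. It follows that $\tilde A=A$, $\tilde B=B$, and $\tilde K=K$.

For the set $E_\ell$, each map is therefore a continuous injection between two $\ell$-dimensional tori. By invariance of domain, it is onto. Given $\theta\in\Theta$, let $K_\ell\in\T_{E_\ell}$ have coordinates $\theta_1,\dots,\theta_\ell$. By Subsection~\ref{ssC}, the $K_\ell$ have limit points, and these are reflectionless on $E$. Their spectra lie in $\bigcap_\ell E_\ell=E$. By Subsection~\ref{ssW}, they have coordinates $\theta$.
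\end{proof}

By uniqueness, the whole sequence $K_\ell$ converges. We use this below to pass from $E_\ell$ to $E$.

To each $\theta\in\Theta$ we now attach two families $K^t\in\T_E$, one for varying a diagonal entry and one for varying an off-diagonal entry. In the formulas, $M_\pm$, $m_-$, $b_0$, and $a_{-1}$ belong to $K^t$.

\smallskip\noindent\emph{Family} (b). For $t\in\R$, determine $K^t$ by $M_-(c_j)=\theta_j-t$. Put
\[
A^t=M_-+t\qquad B^t=M_+-t\qquad D(t)=t-b_0
\]
At infinity, $A^t=z+D(t)+O(z^{-1})$ and $B^t=-t+O(z^{-1})$.

\smallskip\noindent\emph{Family} (a). For $t>0$, determine $K^t$ by $a_{-1}^2m_-(c_j)=t\theta_j$. Put
\[
A^t=a_{-1}^2m_-/t\qquad B^t=(z-b_0+M_+)/t\qquad D(t)=1-a_{-1}^2/t
\]
At infinity, $A^t=(D(t)-1)/z+O(z^{-2})$ and $B^t=z/t+O(1)$.

\smallskip
In both families, $A^t(c_j)=\theta_j$ and $\cI(A^t,B^t)=0$. The function $D$ is continuous, and it takes both signs because $b_0$ and $a_{-1}^{\pm1}$ are bounded on $\T_E$. Note that $D_n^b$ is the function $D$ of family (b) for $\theta=\theta_n+b_n$, while $D_n^a$ is that of family (a) for $\theta=-1/\theta_n$.

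\section{The Sum Rule}\label{s5}

Here we prove Theorem~\ref{T4}. The first task is to express $\cS$ through $\cI$. Put
\[
a_*^2=\frac1{2\pi}\int_Ew\,dx\qquad B_*(z)=\frac1{2\pi}\int_E\frac{w(x)\,dx}{x-z}\qquad A_*=h-B_*
\]
Then $A_*\in\cH$, its finite poles are the $c_j$, and $\Ima A_*=w/2$ a.e.\ on $E$. Let $m_n$ be the $m$-function of $J$ with its first $n$ rows and columns removed.

\begin{lemma}\label{L51}
If $\sigma_\ess(J)\subset E$, then $\cS(\mu)=\cI(A_*,a_*^2m_0)$.
\end{lemma}

\begin{proof}
Both sides are infinite if some $c_j$ is an eigenvalue of $J$. Otherwise let $B=a_*^2m_0$ and
\[
R=\frac{A_*+B}{h}=1+\frac{B-B_*}{h}
\]
Then $R(c_j)=1$ and $R=1+O(z^{-3})$. The zeros of $R$ form $Z(A_*,B)$, and its poles are the $\lambda_k$. On $E$,
\[
\frac{|A_*+B|^2}{4\Ima A_*\Ima B}=|R|^2\,\frac{f_*}{f}
\]
Apply Lemma~\ref{L33} with $\rho=0$.
\end{proof}

Define functions in $\cH$ by
\[
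X_1=z-a_*^2/A_*\qquad Y_n=-1/(X_n-b_n)\qquad X_{n+1}=z+a_n^2Y_n
\]
Thus $X_n$ depends only on the entries that precede $b_n$ in the list $b_1,a_1,b_2,\dots$, and $Y_n$ only on those that precede $a_n$. At infinity, $X_n=z+O(z^{-1})$ and $Y_n=-z^{-1}+O(z^{-2})$. Since $X_1(c_j)=c_j$, the recursion for $P_n$ gives
\[
(X_n(c_j))_j=\theta_n+b_n\qquad (Y_n(c_j))_j=-1/\theta_n
\]
Combine Lemma~\ref{L51} with \eqref{inv} and the stripping relation $-1/m_{n-1}=z-b_n+a_n^2m_n$. This shows that, when $\sigma_\ess(J)\subset E$,
\begin{equation}\label{strip}
\cS(\mu)=\cI(X_n,\,a_n^2m_n-b_n)=\cI\bigl(Y_n,\,-1/(a_n^2m_n)\bigr)
\end{equation}

Say that $B\in\cH$ has \emph{parameter} $t$ if $B=-t+O(z^{-1})$ in case (b), or $B=z/t+O(1)$ in case (a).

\begin{proposition}\label{P52}
Let $A\in\cH$ obey $A=z+O(z^{-1})$ in case {\rm(b)}, or $A=-z^{-1}+O(z^{-2})$ in case {\rm(a)}. Form the corresponding family for $\theta=(A(c_j))_j$. Suppose $\cI(A,B)<\infty$ for some $B$ having a parameter. Then $\psi(t)=\cI(A,B^t)$ is finite and convex, $\psi'=D$, and $\psi(t)$ is the minimum of $\cI(A,B)$ over all $B$ with parameter $t$.
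\end{proposition}

\begin{proof}
Let $B$ have parameter $s$, and apply Theorem~\ref{T31} with $(\tilde A,\tilde B)=(A^t,B^t)$. In both cases the expansions at infinity give $\rho=D(t)(s-t)$. Hence
\[
\cI(A,B)=\psi(t)+\cI(A^t,B)+D(t)(s-t)
\]
This shows that $\psi$ is finite. Taking $s=t$ gives the minimum property. Taking $B=B^s$ gives $\psi(s)\ge\psi(t)+D(t)(s-t)$, so $\psi$ is convex and the continuous function $D$ is its derivative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $S_k$ be the infimum of $\cS$ over all Jacobi matrices that share with $J$ the first $k$ entries of the list $b_1,a_1,b_2,\dots$. Only matrices with essential spectrum in $E$ compete, since $\Tr F$ is infinite for the others. The measure $f_*\,dx$ shows that $S_0=0$.

Suppose $S_{2n-2}<\infty$, and apply Proposition~\ref{P52} in case (b) to $A=X_n$. Each $B^t$ has the form $a^2m-t$, where $m$ is the $m$-function of half of an element of $\T_E$. So \eqref{strip} gives $S_{2n-2}=\min\psi$ and $S_{2n-1}=\psi(b_n)$. In the same way, case (a) with $A=Y_n$ gives $S_{2n-1}=\min\psi$ and $S_{2n}=\psi(a_n^2)$ for the corresponding $\psi$.

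Thus $D_n^b$ and $D_n^a$ are nondecreasing, and the increments of $S_k$ are their integrals from any zero up to $b_n$ and $a_n^2$, respectively. To locate a zero of $D_n^a$, let $K_n\in\T_E$ have $(M_-(c_j))_j=\theta_n$. Shift it so that site $1$ becomes site $0$. The new $m_-$ is the old $-1/M_-$, and the new $a_{-1}$ is $\hat a_n$. The shifted matrix is therefore the member $t=\hat a_n^2$ of family (a) for $-1/\theta_n$, and $D_n^a(\hat a_n^2)=0$.

It follows that the right side of \eqref{sumrule} is $\lim S_k$, which is at most $\cS(\mu)$.

For the reverse inequality, note that $S_{2n-1}$ is attained by a matrix $J_n$ that agrees with $J$ through $b_n$ and continues with entries of an element of $\T_E$. The $J_n$ are uniformly bounded and converge strongly to $J$, so the spectral measure of each basis vector converges weakly. The first term in \eqref{S} is weakly lower semicontinuous \cite[Corollary~5.3]{KS}. Since $F$ is nonnegative and lower semicontinuous, so is each diagonal entry of $F(J)$ as a function of $J$. By Fatou's lemma, the same is true of $\Tr F(J)$. Hence $\cS(\mu)\le\lim S_{2n-1}$.
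\end{proof}

\section{The Killip--Simon Theorem for Parreau--Widom Sets}\label{s6}

In this section and the next, $E$ is a Parreau--Widom set. Theorem~\ref{T2} will follow from

\begin{proposition}\label{P61}
For every $\theta$ and all $t\ne s$, the quantity
\[
\frac{|D(t)-D(s)|}{|t-s|}\quad\text{in family {\rm(b)}},\qquad\frac{|D(t)-D(s)|}{\Capa(E)^2\,|t^{-1}-s^{-1}|}\quad\text{in family {\rm(a)}}
\]
lies in $[e^{-4W},e^{4W}]$.
\end{proposition}

\begin{proof}
By the convergence noted in Section~\ref{s4}, and since $\Capa(E_\ell)\to\Capa(E)$ and $g_\ell\le g$, it suffices to treat $E_\ell$.

There, $A^t$ and $-B^t$ are the two branches of a function $N^t$ on the Riemann surface, namely $M+t$ in case (b) and $(M-z+b_0)/t$ in case (a). It has one simple pole on each $T_j$ and one more, at $\infty_\up$ in case (b) and at $\infty_\dn$ in case (a). The difference $\Delta=N^t-N^s$ is not identically zero. Let $\mathcal Z$ be the sum of the divisor of $\Delta$ and the polar divisors of $N^t$ and $N^s$. Then $\mathcal Z\ge0$ and $\deg\mathcal Z=2\ell+2$.

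The functions $N^t$ and $N^s$ agree, in $\R\cup\{\infty\}$, at the point $c_j$ of the sheet $\up$. So $\mathcal Z$ contains this point. Since $\Delta$ is real on $T_j$, it has an even number of zeros and poles there, counting multiplicity. Hence $\mathcal Z$ has degree at least two on each $T_j$. In case (b), $\mathcal Z\ge2\infty_\up$ because $\Delta$ is finite at $\infty_\up$. In case (a), $\mathcal Z\ge\infty_\up+\infty_\dn$.

This accounts for all of $\mathcal Z$. The divisor of $\Delta$ is therefore
\begin{equation}\label{div}
k(\infty_\dn-\infty_\up)+\sum_{j\le\ell}(c_j+y_j-x_j-x_j')
\end{equation}
with $c_j,y_j,x_j,x_j'\in T_j$, where $k=0$ in case (b) and $k=-1$ in case (a).

Apply \eqref{green} to $\Delta$ and let $z\to\infty$. The sum over $i$ is at most $4W$ in absolute value. In case (b), $\Delta_\up\to D(t)-D(s)$ and $\Delta_\dn\to t-s$. In case (a),
\[
z\Delta_\up\to D(t)-D(s)\qquad\Delta_\dn/z\to s^{-1}-t^{-1}
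\]
while $g_\ell(z)-\log|z|\to-\log\Capa(E_\ell)$. The claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The function $D_n^b$ is increasing, with difference quotients in $[e^{-4W},e^{4W}]$, and $D_n^b(b_n)=b_n-\hat b_n$. Substituting $y=D_n^b(t)$ shows that the first integral in \eqref{sumrule} is within a factor $e^{4W}$ of $\frac12(b_n-\hat b_n)^2$. The second is within the same factor of
\[
\Capa(E)^2\int_{\hat a_n^2}^{a_n^2}(\hat a_n^{-2}-t^{-1})\,dt=\Capa(E)^2\,G(a_n/\hat a_n)
\]
This proves \eqref{two}.

The $\hat a_n$ lie in a compact subset of $(0,\infty)$, so the sum in \eqref{two} is finite exactly when \eqref{l2} holds. Next, $\Tr F(J)<\infty$ is equivalent to (i) and (ii). Finally, $w\log f_*$ and $w\log^+f$ are integrable because $w\in L^p$, so the first term in \eqref{S} is finite exactly when (iii) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3}]
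By compactness and uniqueness, $\hat a_n$ and $\hat b_n$ are continuous in $(c_j)_j$. Integrate \eqref{two} against $\nu$. Lemma~\ref{L32} with $\delta=\frac13$ bounds $\int w\,|\log f_*|$ and $\int w\log^+f$ uniformly in $(c_j)_j$. So $\cS(\mu)$ has finite mean exactly when (i)--(iii) hold for $\bar w,\bar F$.

On the coefficient side, $G(a)\ge(a-1)^2$ gives one implication. Conversely, if the sum in \eqref{l2} has finite mean, then $\inf a_n>0$, and so $G(a_n/\hat a_n)\le C(a_n-\hat a_n)^2$ uniformly.

For real $x\notin\overline{U_j}$, the mean of $|x-c|^{-2}$ over $c\in U_j$ is $|x-l_j|^{-1}|x-r_j|^{-1}$. By convexity, the mean over the middle third is smaller. Hence the modulus of the $j$th factor in \eqref{h} has $\nu$-mean at most $1$. Independence and Fatou's lemma give $\bar w\le C$. They also show that, for $t\in U_j$ and fixed $c_j$, the mean of $|h(t)|$ is at most $C\sqrt{(t-l_j)(r_j-t)}/|t-c_j|$. Integrating in $t$, and then in $c_j$, gives the bound on $\bar F$.
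\end{proof}

\section{Approach to the Isospectral Torus}\label{s7}

To prove Theorem~\ref{T5}, we must know that a change in $t$ has a controlled effect on distant entries of $K^t$.

\begin{proposition}\label{P71}
In family {\rm(b)}, and in family {\rm(a)} for $t,s$ in a fixed compact subset of $(0,\infty)$,
\[
|a_k(K^t)-a_k(K^s)|+|b_k(K^t)-b_k(K^s)|\le Ce^{k/4}|t-s|\qquad(k\ge0)
\]
with $C$ independent of $\theta$, $k$, $t$, and $s$.
\end{proposition}

\begin{proof}
We work on $E_\ell$ for large $\ell$, with constants independent of $\ell$. Put $\varepsilon=|t-s|$. Unmarked objects belong to $K^t$, and those with a tilde to $K^s$.

Let $V\subset\C$ be open with compact closure in $\C\setminus E$. Write $X\lesssim Y$ if $|X|\le C|\Ima z|^{-C}Y$ on $V\setminus\R$, where $C$ may depend on $V$. If $X$ is analytic on $V$ and $Y$ is constant, this implies $|X|\le C'Y$ on compact subsets of $V$, by subharmonicity of $\log|X|$. For any points $x_j\in\overline{U_j}$,
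\begin{equation}\label{har}
\exp\Bigl(\sum_jg(z,x_j)\Bigr)\lesssim1\qquad\prod_j\Bigl(1+\frac{|U_j|}{|z-x_j|}\Bigr)\lesssim1
\end{equation}
Indeed, all but finitely many gaps stay a fixed distance from a connected compact subset of $\Omega$ containing $V\cup\{\infty\}$ in its interior. For those gaps, use $\sum|U_j|<\infty$ and Harnack's inequality $g(z,x_j)\le Cg(x_j)$. Each remaining gap contributes a power of $|\Ima z|^{-1}$.

\emph{Step 1.} By \eqref{div}, $\Delta_\up\Delta_\dn$ is a constant times
\[
\prod_{j\le\ell}\frac{(z-c_j)(z-y_j)}{(z-x_j)(z-x_j')}
\]
where points are identified with their projections. By Proposition~\ref{P61}, the constant is $O(\varepsilon^2)$. Also $\Delta_\dn/\Delta_\up\lesssim1$, by \eqref{green} and \eqref{har}. Hence $B^t-B^s=-\Delta_\dn\lesssim\varepsilon$.

We have $b_0-\tilde b_0=O(\varepsilon)$. In case (b) this follows from Proposition~\ref{P61}. In case (a) it follows by integrating $\Delta_\dn/z$ over a large circle. Since $\tilde M_+\lesssim1$, we get in both cases
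\[
M_+-\tilde M_+\lesssim\varepsilon
\]

\emph{Step 2.} Put $v_k=u_0^+u_k^-$. Both $v_k$ and $M_+v_k$ are analytic in $\C\setminus E_\ell$. Let $M^{(i)}$ be the function $M$ for the matrix shifted by $i$ sites. Since $M^{(i+1)}=z-b_{i+1}-a_i^2/M^{(i)}$, the zeros of $M^{(i)}$ are $\infty_\dn$ and the finite poles of $M^{(i+1)}$. So the divisor of $\Psi=\prod_{i=0}^{k-1}M^{(i)}/a_i$ is $k(\infty_\dn-\infty_\up)$ plus at most one zero and one pole on each $T_j$. Its branches are $u_k^-/u_0^-$ and $u_k^+/u_0^+$, whence $v_k^2=\cG_{00}\cG_{kk}\Psi_\up/\Psi_\dn$.

Since $E$ is regular, we can choose a cycle $\Gamma$ winding once around $E$, and a neighborhood $V$ of $\Gamma$ on which $g<\frac18$. Then \eqref{green} and \eqref{har} give $v_k\lesssim e^{k/8}$. For $k\ge1$ and $i\in\{k,k+1\}$, the function $(M_+-\tilde M_+)v_i\tilde v_k$ is analytic off $E_\ell$, so
\begin{equation}\label{cont}
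\Bigl|\oint_\Gamma(M_+-\tilde M_+)\,v_i\tilde v_k\,dz\Bigr|\le C\varepsilon e^{k/4}
\end{equation}

\emph{Step 3.} Write $M_+=\int(x-z)^{-1}d\eta$. Let $\phi_k$ be the orthonormal polynomial of degree $k-1$ for $\eta$; its leading coefficient is $(a_0\cdots a_{k-1})^{-1}$. Comparing values at $k=0$ and $k=1$ shows that $v_k=\cG_{0k}-\phi_k$.

Move $\Gamma$ to a large circle. Since $\cG_{0k}=O(z^{-k-1})$ and $M_+-\tilde M_+=O(z^{-1})$, the terms containing $\cG$ or $\tilde\cG$ contribute nothing. Thus \eqref{cont} bounds $\int\phi_i\tilde\phi_k\,(d\eta-d\tilde\eta)$. Put $\kappa_k=\prod_{n=0}^{k-1}a_n/\tilde a_n$. By orthogonality, this integral equals
\[
\kappa_k-\kappa_k^{-1}\quad(i=k)\qquad\qquad\frac1{a_k\kappa_k}\sum_{n=1}^k(b_n-\tilde b_n)\quad(i=k+1)
\]
We may assume $\varepsilon e^{k/4}\le1$, since otherwise the proposition is trivial. Then $\log\kappa_k$ and $\sum_{n=1}^k(b_n-\tilde b_n)$ are both $O(\varepsilon e^{k/4})$. Take differences in $k$, and let $\ell\to\infty$.
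\end{proof}

\begin{proof}[Proof of Theorem~\ref{T5}]
By Theorem~\ref{T2} or Corollary~\ref{C3}, there is a choice of the $c_j$ for which $\varepsilon_n=|a_n-\hat a_n|+|b_n-\hat b_n|$ is in $\ell^2$. In particular, $\inf a_n>0$.

Let $K_n$ be as in the proof of Theorem~\ref{T4}. Its shift is the member $t=\hat a_n^2$ of family (a) for $-1/\theta_n$. Let $K_n'$ be the member $t=a_n^2$ of that family.

Since $\theta_{n+1}+b_{n+1}=(c_j)_j-a_n^2/\theta_n$, the matrix $K_n'$ also belongs to family (b) for $\theta_{n+1}+b_{n+1}$. Its parameter there is $t=b_0(K_n')$, a zero of $D_{n+1}^b$. The member $t=b_{n+1}$ of this family is $K_{n+1}$. By Proposition~\ref{P61}, the two parameters differ by at most $e^{4W}\varepsilon_{n+1}$.

Applying Proposition~\ref{P71} twice, we find that the entries of $K_{n+1}$ at site $k\ge0$ differ from those of $K_n$ at site $k+1$ by at most $Ce^{k/4}(\varepsilon_n+\varepsilon_{n+1})$. Telescoping gives
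\[
|a_{n+k}-a_k(K_n)|+|b_{n+k}-b_k(K_n)|\le Ce^{k/4}\sum_{i=0}^k\varepsilon_{n+i}
\]
Hence $d_n(J,\T_E)\le C\sum_{i\ge0}e^{-3i/4}\varepsilon_{n+i}$, which is square summable.
\end{proof}

\section{A Counterexample}\label{s8}

When gaps are plentiful, a small constant shift moves any given energy into one of them. We use this to make every energy meet long barriers.

\begin{proof}[Proof of Theorem~\ref{T6}]
Start from $[0,1]$. At stage $k\ge1$, remove from each remaining interval its open middle portion of relative length $(k+1)^{-2}$. Let $E$ be what is left. Since $\prod_k(1-(k+1)^{-2})=\frac12$, every interval in the construction has at least half of its length in $E$. So $E$ is homogeneous.

The intervals present before stage $k$ have length between $2^{-k}$ and $2^{1-k}$. Put $\gamma_k=2^{-k-2}(k+1)^{-2}$. Each $x\in E$ is then within $2^{-k}$ of the center of a gap of length at least $4\gamma_k$. Thus there is an integer $i$ with
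\begin{equation}\label{hit}
|i|\le4(k+1)^2\qquad\dist(x-i\gamma_k,E)\ge\gamma_k
\end{equation}

Build $v$ from consecutive blocks. For $k=1,2,\dots$ in turn, and for each $|i|\le4(k+1)^2$, let $v=i\gamma_k$ on a block of $2k^2/\gamma_k$ sites. Stage $k$ occupies $O(k^62^k)$ sites, and $|v|\le2^{-k}$ on them. Therefore $v\in\ell^q$ for all $q>1$. In particular, \eqref{dks} holds and $\sigma_\ess(J)\subset E$.

Suppose that $f>0$ on a subset of $E$ of positive measure. By the stripping relation, the density for the once-stripped matrix is also positive a.e.\ on that subset. For orthonormal polynomials $p_n$, the series $\sum n^{-2}p_n^2$ converges a.e.\ with respect to their measure. Applying this to both measures, we find $x\in E$ and two solutions of the recursion at energy $x$ that are $O(n)$ and have nonzero constant Wronskian.

Let $u$ be either solution. Given $k\ge2$, take $i$ as in \eqref{hit}, and let $\chi$ be the indicator of the corresponding block. With $y=x-i\gamma_k$, the vector $(K-y)(\chi u)$ is supported on four sites at the ends of the block, and its entries are $O(k^62^k)$. Since $\dist(y,\sigma(K))\ge\gamma_k$, the Combes--Thomas estimate \cite{CT} gives
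\[
|\cG_{mn}(y)|\le C\gamma_k^{-1}e^{-c\gamma_k|m-n|}
\]
with absolute constants $C,c>0$. At the two central sites of the block, it follows that $|u_n|\le Ck^84^ke^{-ck^2}$. This tends to zero as $k\to\infty$, for both solutions, contradicting constancy of the Wronskian.
\end{proof}

\end{document}
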